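# Optimal far-apart Erdős–Pósa bounds for long cycles, and an extension to planar minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every graph either has $k$ cycles of length at least $\ell$ that are pairwise at distance greater than $d$, or has $O(k\log k+k\ell/d)$ balls of radius $4d$ that meet all such cycles. The number of balls is optimal up to an absolute constant, simultaneously in $k$, $\ell$ and $d$. The same method proves the far-apart Erdős–Pósa property for every planar minor, as conjectured by Albrechtsen and Davies. It also gives a coarse Gallai theorem with radius independent of $k$, as conjectured by Distel, Giocanti, Hodor, Legrand-Duchesne and Micek.

## 1. Introduction

Graphs are finite and simple, and logarithms are to base 2. Throughout, $k,d\ge1$ and $\ell\ge3$ are integers. We write $B(X,r)$ for the set of vertices of $G$ at distance at most $r$ from $X$. A *$d$-packing* is a family of subgraphs that are pairwise at distance greater than $d$ in $G$. A cycle is *long* if its length is at least $\ell$, and *short* otherwise.

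### Previous results

Suppose that $G$ has no $d$-packing of $k$ long cycles. The best known results give the following families of balls meeting all long cycles.

* Chudnovsky, Dujmović, Joret, Kaul, Micek, Morin and Scott [1] obtain $O(\ell k\log k)$ balls of radius $21d$. This extends the case $\ell=3$, due to Dujmović, Joret, Micek and Morin [3]. It is also shown in [1] that the radius must be at least $d$.
* Albrechtsen, Bonamy, Bourneuf and Davies [2] obtain $O(k\log k)$ balls of radius $O(\max\{\ell,d\})$. They remark that neither this result nor that of [1] appears to imply the other.
* For $d=1$, Ahn, Gollin, Huynh and Kwon [4] obtain $O(\ell k\log k)$ balls of radius $1$.

For vertex-disjoint long cycles, the optimal size of a hitting set is $\Theta(k\log k+k\ell)$, by Mousset, Noever, Škorić and Weissenberger [5].

### New results

**Theorem 1.** *There is an absolute constant $c$ such that every graph has either a $d$-packing of $k$ long cycles, or a vertex set $X$ with*
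$$|X|\le c\,k\log(2k)+(k-1)\left\lceil \frac{\ell}{2d}\right\rceil$$
*such that $B(X,4d)$ meets every long cycle.*

This improves both bounding functions of [1]. Applied with $\max\{\ell,d\}$ in place of $d$, it also gives the long-cycle theorem of [2].

To state its sharpness, let $F(k,\ell,d,R)$ be the least number of balls of radius $R$ that suffice to meet all long cycles in every graph with no $d$-packing of $k$ long cycles.

**Theorem 2.**

*(a) For $k\ge2$ and $R\ge4d$, we have $F(k,\ell,d,R)=\Theta(k\log k+k\ell/R)$, with absolute implied constants.*

*(b) If $k\ge4$, $d$ is divisible by $4$, and $R<7d/4$, then $F(k,\ell,d,R)=\infty$.*

A graph has a long cycle exactly when it has the cycle of length $\ell$ as a minor. We extend the far-apart Erdős–Pósa property from cycles to all planar graphs.

**Theorem 3.** *For every planar graph $H$ there is a polynomial $f_H$ with the following property. For all $k$ and $d$, every graph $G$ has either a $d$-packing of $k$ subgraphs that each have an $H$ minor, or a set $X$ of at most $f_H(k)$ vertices such that $G-B(X,5d)$ has no $H$ minor. If $H$ is connected, radius $4d$ suffices.*

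This proves a conjecture of Albrechtsen and Davies, reported by Chudnovsky, Reinald and Thomassé [6], who proved the case $d=1$.

An *$S$-cycle* is a cycle meeting a prescribed vertex set $S$. An *$A$-path* is a path joining two distinct vertices of a prescribed set $A$.

**Theorem 4.** *Let $G$ be a graph and let $S,A\subseteq V(G)$.*

*(a) Either $G$ has a $d$-packing of $k$ $S$-cycles, or at most $c\,k\log(2k)$ balls of radius $4d$ meet all $S$-cycles.*

*(b) Either $G$ has a $d$-packing of $k$ $A$-paths, or at most $48000k$ balls of radius $4d$ meet all $A$-paths.*

For $S$-cycles, Ahn and Kwon [7] treated $d=1$ with $O(k^{13})$ balls. For $A$-paths, Distel et al. [8] obtained a radius depending on both $k$ and $d$, and conjectured that the dependence on $k$ can be removed. For $d=1$, the results of [4,6,7] have radius $1$, which we do not recover. We have not optimised the constants in the numbers of balls.

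### Method

We explore the $d$-neighbourhood of each object one vertex at a time. An exploration stops when it has met a prescribed fraction of the other stopped explorations. Kakutani's fixed-point theorem makes this circular rule consistent, and also ensures that the meeting places are spread out. The explorations then meet often enough to be joined into new objects, and rarely enough for those objects to be packed greedily.

The stopping rule is inspired by stable partitions and fractional stable matchings [9,10].

## 2. The equilibrium lemma

Fix $G$ and $d$, and put $r=\lfloor d/4\rfloor$.

### 2.1 Pieces and links

A *scan* is a sequence $x_0,\dots,x_q$ of distinct vertices in which every vertex except the first is adjacent to an earlier one. Its *root* is $x_0$. Its *list* is obtained by writing down the blocks
$$B(x_0,d),\ B(x_1,d),\ \dots,\ B(x_q,d)$$
one after another, each in a fixed order of non-decreasing distance from its centre. A vertex may occur in several blocks.

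A *piece* is a non-empty initial segment of a list. A piece remembers its scan and root, but in set operations it stands for its set of vertices. For a piece $Q$:

* its *tip* is its last entry, and $Q^-$ is obtained by removing that entry;
* its *head* $Q^\circ$ is the piece formed by the entries of $Q$ in the first block;
* $Q$ is *full* if it is the whole list.

Let $z\in Q$, and suppose that $z$ first occurs in the block of $x_i$. The *stem* of $z$ in $Q$ is $x_0,\dots,x_i$. Its *spur* is a fixed shortest path from $x_i$ to $z$. By the order of the list, the spur lies in $Q$, and $B(x_j,d)\subseteq Q$ for all $j<i$.

For every ordered pair $(Q,P)$ of intersecting pieces, possibly equal, fix a vertex $z\in Q\cap P$. The *bridge* of the pair is the union of the spurs of $z$ in $Q$ and in $P$. The *link* is the union of the bridge and the two stems. It is a connected subset of $Q\cup P$ containing both roots.

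A spur has at most $d+1\le4(r+1)$ vertices. We can therefore fix a set $N(Q,P)$ of at most eight vertices of the bridge such that the whole bridge lies in $B(N(Q,P),r)$. Every vertex $x$ of the link then satisfies
$$B(x,d)\subseteq Q\cup P\quad\text{or}\quad x\in B(N(Q,P),r).\tag{1}$$

### 2.2 The fixed point

Let $m\ge1$, $M\ge n\ge1$ and $K\ge0$ be integers. Suppose we are given a collection of *batches*, each a sequence of $m$ scans, with the following properties.

**(H1)** For every $X\subseteq V(G)$ with $|X|\le n+M$, there is a batch whose scans all avoid $B(X,4d)$.

**(H2)** If $K>0$, then in each batch, every vertex of $G$ is within distance $d$ of the roots of at most $m/(Kn)$ scans.

A *state* is a batch together with one piece of each of its $m$ scans. There are finitely many states. For a probability distribution $p$ on states, make the following definitions.

* $\lambda$ is the law of the piece in a uniformly random position of a $p$-random state, and $\rho$ is the law of its head.
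* $\omega=n\lambda+Kn\rho$. A piece $P$ is *live* if $\omega(P)>0$.
* The *load* of a vertex set $W$ is $L(W)=\sum_{P:\,P\cap W\ne\emptyset}\omega(P)$. It is monotone and subadditive.
* $\mu$ is the measure on $V(G)$ given by $\mu(z)=\sum\lambda(Q)\omega(P)$, summed over the intersecting pairs $(Q,P)$ with $z\in N(Q,P)$.

**Lemma 5.** *Under (H1) and (H2), there is a distribution $p$ such that:*

*(a) every piece $Q$ with $\lambda(Q)>0$ is full or has $L(Q)\ge3$;*

*(b) every live piece $P$ has $L(P)\le6$;*

*(c) every vertex $z$ of a live piece has $\mu(B(z,d+2r))\le48/M$.*

*Proof.* For any $p$, call a vertex $z$ *heavy* if
$$\lambda\{Q:\text{the tip of }Q\text{ is }z\}>\frac1n\qquad\text{or}\qquad \mu(B(z,d+2r))>\frac{\mu(V(G))}{M}.$$
Call a state *$p$-valid* if each of its pieces $Q$ satisfies three conditions:

* $Q$ contains no heavy vertex;
* $L(Q^-)\le3$;
* $Q$ is full or $L(Q)\ge3$.

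We first show that a $p$-valid state exists. Fewer than $n$ vertices are heavy of the first kind. Among the heavy vertices of the second kind, choose a maximal set whose balls of radius $d+2r$ are pairwise disjoint. This set has fewer than $M$ elements. Let $X$ be the union of these two sets. Since $2(d+2r)\le3d$, all heavy vertices lie in $B(X,3d)$.

By (H1), some batch avoids $B(X,4d)$, so its lists contain no heavy vertex. From each list take the shortest piece of load at least $3$, or the full piece if there is none. The resulting state is $p$-valid.

Let $\Phi(p)$ be the set of distributions supported on $p$-valid states. It is non-empty and convex. For a fixed state, validity is given by non-strict inequalities between continuous functions of $p$. Hence $\Phi$ has a closed graph.

Kakutani's theorem [11] says that a correspondence from a simplex to itself, with closed graph and non-empty convex values, has a fixed point. So we can choose $p\in\Phi(p)$. Then (a) holds.

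For (b), every live piece is contained in a piece $Q$ with $\lambda(Q)>0$, so it suffices to consider such a $Q$. Let $z$ be its tip. If $z\in P^-$ for some $P$ with $\lambda(P)>0$, then $L(\{z\})\le3$. Otherwise, $z$ is the tip of every piece in the support of $\lambda$ that contains it. As $z$ is not heavy, $n\lambda$ contributes at most $1$ to $L(\{z\})$. By (H2), so does $Kn\rho$. In both cases,
$$L(Q)\le L(Q^-)+L(\{z\})\le6.$$

Finally, $\mu(V(G))\le8\sum_Q\lambda(Q)L(Q)\le48$. Live pieces contain no heavy vertex, so (c) follows. ∎

Whenever (H1) and (H2) hold, we fix such a distribution $p$.

### 2.3 Greedy packing

An *obstacle* is a pair $(U,Y)$, where $U$ is a union of at most $n/2000$ live pieces and $Y$ is a set of at most $n/2000$ vertices of $U$. It is *proper* if $U$ meets every full live piece.

Given an obstacle, an intersecting pair $(Q,P)$ of live pieces is *free* if
$$(Q\cup P)\cap U=\emptyset\quad\text{and}\quad N(Q,P)\cap B(Y,d+2r)=\emptyset.$$
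Otherwise the intersecting pair is *blocked*.

**Lemma 6.** *For every proper obstacle,*
$$\lambda\{Q:Q\text{ is full}\}\le0.003\qquad\text{and}\qquad\sum_{(Q,P)\text{ blocked}}\lambda(Q)\omega(P)\le0.06.$$
*If $K=0$, two independent pieces with law $\lambda$ form a free pair with probability greater than $1/n$.*

*Proof.* For every vertex set $W$, the pieces meeting $W$ have $\lambda$-mass at most $L(W)/n$. Lemma 5(b) gives $L(U)\le0.003n$. So the pieces meeting $U$ have $\lambda$-mass at most $0.003$, which proves the first bound.

For the second bound, consider the three ways in which a pair can be blocked.

* Pairs in which $Q$ meets $U$ contribute at most $0.003\cdot6=0.018$.
* Pairs in which $P$ meets $U$ contribute at most $L(U)\cdot6/n\le0.018$.
* Pairs in which $N(Q,P)$ meets $B(Y,d+2r)$ contribute at most $\mu(B(Y,d+2r))\le48|Y|/M\le0.024$.

By Lemma 5(a), the sum of $\lambda(Q)\omega(P)$ over all intersecting pairs is $\sum_Q\lambda(Q)L(Q)\ge3\cdot0.997$. The sum over free pairs therefore exceeds $1$. When $K=0$ we have $\omega=n\lambda$, which gives the last assertion. ∎

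**Lemma 7.** *Let $j\ge1$ and $n\ge16000jk$. Let $\mathcal F$ be a family of non-null subgraphs of $G$ such that:*

* *every scan of every batch contains the vertex set of a member of $\mathcal F$;*
* *for every proper obstacle, some member of $\mathcal F$ has all its vertices in the links of at most $j$ free pairs.*

*Then $\mathcal F$ contains a $d$-packing of size $k$.*

*Proof.* For $i=1,\dots,k$ we choose $D_i\in\mathcal F$, a union $U_i$ of at most $2j$ live pieces, and a set $Y_i\subseteq U_i$ of size at most $8j$. At step $i$, let $U$ and $Y$ be the unions of the earlier sets $U_{i'}$ and $Y_{i'}$, respectively. They form an obstacle, since $8jk\le n/2000$.

If a full live piece $Q$ avoids $U$, take $D_i$ inside its scan, and put $U_i=Q$ and $Y_i=\emptyset$. Otherwise the obstacle is proper. In that case take $D_i$ inside the links of at most $j$ free pairs $(Q,P)$. Let $U_i$ be the union of their pieces and $Y_i$ the union of their sets $N(Q,P)$.

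The sets $U_i$ are pairwise disjoint, and the sets $Y_i$ are pairwise at distance greater than $d+2r$. Also $V(D_i)\subseteq U_i$. By (1), every vertex $x$ of $D_i$ satisfies $B(x,d)\subseteq U_i$ or $x\in B(Y_i,r)$.

Suppose that $x\in V(D_i)$ and $x'\in V(D_{i'})$ are within distance $d$, where $i\ne i'$. Since $U_i\cap U_{i'}=\emptyset$, neither $B(x,d)\subseteq U_i$ nor $B(x',d)\subseteq U_{i'}$ holds. Hence $Y_i$ and $Y_{i'}$ are within distance $d+2r$, a contradiction. ∎

The result for $A$-paths is the simplest application.

**Proof of Theorem 4(b).** Put $K=0$ and $n=m=M=16000k$. Assume that the $A$-paths cannot all be met by at most $3n$ balls of radius $4d$.

A batch consists of $m$ $A$-paths, each scanned from one end, with distinct roots. To verify (H1), choose the paths one at a time, avoiding the balls of radius $4d$ around $X$ and around the earlier roots.

Two independent pieces with law $\lambda$ have the same root with probability at most $1/m=1/n$. By Lemma 6, every proper obstacle therefore has a free pair with distinct roots. Its link is connected and contains two vertices of $A$, so it contains an $A$-path. Apply Lemma 7 with $j=1$. ∎

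## 3. Cycles through prescribed turns

A *rooted cycle* is a cycle with a distinguished vertex, its root. Its *turn* is the pair of its edges incident with the root.

**Theorem 8.** *Let $\mathcal C$ be a family of rooted cycles in $G$, let $V(\mathcal C)$ be the union of their vertex sets, and put $c=10^{10}$. At least one of the following holds.*

1. *There is a $d$-packing of $k$ cycles, each of which lies in $B(V(\mathcal C),d)$ and contains the turn of a member of $\mathcal C$.*
2. *At most $c\,k\log(2k)$ balls of radius $4d$ meet all members of $\mathcal C$.*

*Proof.* Put
$$n=M=\lceil3\cdot10^6k\log(2k)\rceil,\qquad K=120,\qquad h=2400n,\qquad m=2h.$$
Then $2n+h\le ck\log(2k)$. Also $h\le2^{33}k^2$, so $\log h\le33\log(2k)$. Thus $j=4\log h$ satisfies $n\ge16000jk$.

Assume that outcome 2 fails. We apply Lemma 7 to the family $\mathcal F$ of cycles that lie in $B(V(\mathcal C),d)$ and contain the turn of a member of $\mathcal C$.

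**Batches.** Consider sequences $C_1,\dots,C_h$ of members of $\mathcal C$, with roots $v_1,\dots,v_h$, such that
$$\operatorname{dist}(v_i,C_{i'})>4d\quad\text{whenever }i<i'.\tag{2}$$
Each such sequence gives a batch of $2h$ scans: list the vertices of each $C_i$ in cyclic order from $v_i$, once in each direction.

Given $X$ with $|X|\le2n$, we can successively choose $C_i$ avoiding $B(X\cup\{v_1,\dots,v_{i-1}\},4d)$. So (H1) holds. The vertices $v_i$ are pairwise more than $4d$ apart, so (H2) holds as well.

Take $p$ from Lemma 5 and fix a proper obstacle.

**A random choice.** Choose a state according to $p$. Independently, form a set $\Pi$ of live pieces by including each piece $P$ independently with probability $1-e^{-\omega(P)}\le\omega(P)$. Then $\mathbb E|\Pi|\le121n$.

Call a piece $Q$ of the state *bad* if one of the following holds:

* (B1) $Q$ meets no member of $\Pi$;
* (B2) $Q^\circ$ meets a member of $\Pi$;
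* (B3) $(Q,P)$ is a blocked pair for some $P\in\Pi$.

Let $Q$ be the piece in a uniformly random position of the state. It has law $\lambda$ and is independent of $\Pi$.

Given $Q$, event (B1) has probability $e^{-L(Q)}$. By Lemmas 5(a) and 6, its overall probability is at most $0.003+e^{-3}<0.053$. By Lemma 6, event (B3) has probability at most $0.06$.

For (B2), let $P$ be an independent piece with law $\lambda$. The probability of (B2) is at most
$$\mathbb E L(Q^\circ)=n\Pr(Q^\circ\cap P\ne\emptyset)+Kn\Pr(Q^\circ\cap P^\circ\ne\emptyset).$$
Condition on $P$. The first probability is at most $L(P)/(Kn)\le6/(Kn)$. The second is at most $1/h$, because each batch has at most one $v_i$ within distance $2d$ of the root of $P$. Hence (B2) has probability at most $6/K+Kn/h=0.1$.

Altogether, $Q$ is bad with probability less than $1/4$. Call an index $i\le h$ *good* if neither of the two pieces belonging to $C_i$ is bad. The expected number of good indices is at least $h/2>2\,\mathbb E|\Pi|$. Fix an outcome with more than $2|\Pi|$ good indices.

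**A short auxiliary cycle.** For each piece $Q$ of a good index, choose $P(Q)\in\Pi$ meeting $Q$. The pair $(Q,P(Q))$ is free. Form a multigraph on $\Pi$ with one edge for each good index: if its pieces are $Q$ and $Q'$, the edge joins $P(Q)$ to $P(Q')$.

This multigraph has more than $2|\Pi|$ edges. Repeatedly deleting vertices of degree at most two leaves a non-empty multigraph of minimum degree at least three. A simple graph of minimum degree at least three on $q$ vertices has a cycle of length less than $2\log q$ [16, Section 1.3]. Since $|\Pi|<h$, our multigraph has a cycle $\Gamma$ with at most $2\log h$ edges. Here a loop or two parallel edges count as a cycle.

**Returning to $G$.** All our scans follow paths. So the link of $(Q,P(Q))$ gives a walk from the root of $Q$ to the root of $P(Q)$. The walk follows the stem and spur in $Q$, and then the spur and stem in $P(Q)$ backwards. Concatenating these walks around $\Gamma$ gives a closed walk $W$ within the links of at most $4\log h=j$ free pairs.

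Let $i$ be the least index used by $\Gamma$. We claim that $W$ visits $v_i$ exactly once, and uses the turn of $C_i$ there.

Let $Q$ be either piece of index $i$. It meets a member of $\Pi$, whereas its head does not. Thus $Q$ extends beyond the first block, and $Q^\circ=B(v_i,d)$ is disjoint from every member of $\Pi$. We now check each part of $W$.

* The stems and spurs taken in members of $\Pi$ avoid $v_i$.
* Pieces of an index $i'>i$ lie in $B(V(C_{i'}),d)$, so they avoid $v_i$ by (2).
* For either piece $Q$ of index $i$, the chosen vertex $z\in Q\cap P(Q)$ lies outside $B(v_i,d)$. Its spur has length at most $d$, so it avoids $v_i$. Its stem in $Q$ therefore has at least one edge, and leaves $v_i$ along $C_i$ without returning.

The two stems of index $i$ leave $v_i$ in opposite directions, which proves the claim.

Deleting the visit to $v_i$ from $W$ leaves a walk in $G-v_i$ between the two neighbours of $v_i$ on $C_i$. This walk contains a path between them. Adding the turn gives a cycle. All live pieces lie in $B(V(\mathcal C),d)$, so this cycle belongs to $\mathcal F$. Lemma 7 now gives outcome 1. ∎

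**Proof of Theorem 4(a).** Root every $S$-cycle at a vertex of $S$, and apply Theorem 8. ∎

## 4. Long cycles

As in the vertex-disjoint setting (see [5]), we first remove cycles of intermediate length. After that, a single turn certifies that a cycle is long.

**Lemma 9.** *Suppose that a graph $G'$ has no cycle with length in $[\ell,2\ell)$. Then every long cycle of $G'$ has two consecutive edges that lie in no common short cycle of $G'$.*

*Proof.* For edges $e,f$, write $e\sim f$ if $e=f$ or some short cycle contains both. The union of two short cycles sharing an edge is 2-connected and has fewer than $2\ell$ vertices. Any two of its edges lie on a common cycle within it, and that cycle must be short. Thus $\sim$ is an equivalence relation.

Suppose the lemma fails. Then one equivalence class forms a subgraph $J$ containing a long cycle. Any two vertices of $J$ lie on a short cycle of $J$, so $J$ has diameter less than $\ell$.

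Let $C$ be a shortest long cycle in $J$. Its length is at least $2\ell$, so two of its vertices are at distance at least $\ell$ along $C$. Take a shortest path between them in $J$, and split it at its vertices on $C$. By the triangle inequality, one of the resulting subpaths is shorter than the distance along $C$ between its ends.

This subpath, together with a longest arc of $C$ between its ends, forms a cycle in $J$. That cycle is shorter than $C$ and has length greater than $|C|/2\ge\ell$, a contradiction. ∎

**Proof of Theorem 1.** Assume that $G$ has no $d$-packing of $k$ long cycles. Take a maximal $d$-packing of cycles with lengths in $[\ell,2\ell)$. It has at most $k-1$ members. Let $Z$ be the union of their vertex sets.

On each member choose at most $\lceil\ell/(2d)\rceil$ vertices so that every vertex of the member is within distance $2d$ of a chosen one. The set $X_0$ of chosen vertices satisfies $B(Z,2d)\subseteq B(X_0,4d)$.

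By maximality, Lemma 9 applies to $G'=G-B(Z,d)$. Let $\mathcal C$ consist of all long cycles in $G-B(Z,2d)$, each rooted so that its turn lies in no short cycle of $G'$.

We have $B(V(\mathcal C),d)\subseteq V(G')$. Hence all cycles in outcome 1 of Theorem 8 would be long, and that outcome is impossible. So there is a set $X_1$ of at most $ck\log(2k)$ vertices such that $B(X_1,4d)$ meets all members of $\mathcal C$. Take $X=X_0\cup X_1$. ∎

## 5. Planar minors

We use three known facts about treewidth.

**(T1)** There is a polynomial $\gamma$ such that every graph of treewidth at least $\gamma(a)$ has the $a\times a$ grid as a minor [12]. For $a\ge2$ this grid has treewidth $a$. Every planar graph is a minor of some grid.

**(T2)** Let a graph of treewidth less than $w$ have non-negative vertex weights. Then one can delete at most $w$ vertices so that every remaining component has at most half of the total weight [17].

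**(T3)** In a graph of treewidth less than $w$, consider a family of non-null subgraphs, each with at most $b$ components. Either it has $m$ disjoint members, or at most $2b^2w(m-1)$ vertices meet all its members. This is Alon's theorem [13] applied to the tree of a tree-decomposition, as in [1].

**Theorem 10.** *For every $w\ge2$ there is a polynomial $f_w$ with the following property. Let $\mathcal F$ be a family of non-null connected subgraphs of $G$ such that every subgraph of $G$ of treewidth at least $w$ contains a member of $\mathcal F$. Then either $\mathcal F$ contains a $d$-packing of size $k$, or at most $f_w(k)$ balls of radius $4d$ meet all its members.*

*Proof.* Put
$$t=16w,\qquad j=t^4,\qquad n=16000jk,\qquad m=M=400t^8n^{j},\qquad K=0.$$
A batch consists of scans of the vertex sets of $m$ pairwise disjoint members of $\mathcal F$.

Suppose first that (H1) fails for a set $X$. Then $G-B(X,4d)$ has no $m$ disjoint subgraphs of treewidth at least $w$. By (T1), its treewidth is less than $\gamma(mw)$. By (T3), at most $2m\gamma(mw)$ vertices meet all members of $\mathcal F$ in it. Together with $X$, this gives at most $n+M+2m\gamma(mw)$ centres, which is polynomial in $k$.

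We may therefore assume (H1). Take $p$ from Lemma 5 and fix a proper obstacle. By Lemma 7, it suffices to find $t^4$ free pairs whose links together induce a graph of treewidth at least $w$.

**Choosing the pairs.** Choose $2t$ independent states $\alpha_1,\dots,\alpha_t,\beta_1,\dots,\beta_t$ according to $p$. In each state choose $t$ positions independently and uniformly. Denote the resulting pieces of $\alpha_a$ by $Q_{a,1},\dots,Q_{a,t}$, and those of $\beta_b$ by $P_{b,1},\dots,P_{b,t}$.

We claim that with positive probability all of the following hold.

1. All $t^4$ pairs $(Q_{a,u},P_{b,v})$ are free.
2. Within each state, the chosen positions are distinct.
3. The bridges of $(Q_{a,u},P_{b,v})$ and $(Q_{a',u'},P_{b',v'})$ are disjoint whenever $a\ne a'$ and $b\ne b'$.

For a non-negative function $\phi$ on pieces, let $\bar\phi(\alpha)$ be its average over the pieces of a state $\alpha$. Jensen's inequality gives
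$$\mathbb E\prod_{a,u}\phi(Q_{a,u})=\bigl(\mathbb E\,\bar\phi(\alpha_1)^t\bigr)^t\ge\bigl(\mathbb E_{Q\sim\lambda}\phi(Q)\bigr)^{t^2}.\tag{3}$$
The same holds for the pieces $P_{b,v}$.

Let $g(Q,P)$ be the indicator that $(Q,P)$ is a free pair. Let $Q,P$ be further independent pieces with law $\lambda$. Applying (3) conditionally, followed by Jensen's inequality, once on each side, we obtain
$$\mathbb E\prod_{a,u,b,v}g(Q_{a,u},P_{b,v})\ge\Bigl(\mathbb E\prod_{b,v}g(Q,P_{b,v})\Bigr)^{t^2}\ge\bigl(\mathbb E\,g(Q,P)\bigr)^{t^4}.$$
By Lemma 6, property 1 thus has probability at least $n^{-j}$.

Property 2 fails with probability at most $2t\binom t2/m\le t^3/m$.

Two pairs as in property 3 come from four independent states, so their four pieces are independent with law $\lambda$. Condition on the first pair, assume that its pieces intersect, and let $N$ be its set $N(Q_{a,u},P_{b,v})$. If the second pair also intersects and the two bridges meet, then $N(Q_{a',u'},P_{b',v'})$ meets $B(N,2r)$. By Lemma 5(c), this has probability at most
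$$\mu(B(N,2r))/n\le384/M.$$
So the probability that some two such bridges exist and meet is at most $384t^8/M$.

Since $t^3/m+384t^8/M<n^{-j}$, the claim follows. Fix an outcome satisfying properties 1–3, and let $D$ be the subgraph induced by the union of the $t^4$ links.

**The treewidth of $D$.** Every vertex $x$ lies in at most $4t^3$ of these links, counted by their indices $(a,u,b,v)$:

* By property 2, for each $a$ the vertex $x$ lies in the scan of at most one $Q_{a,u}$. So it lies in the first stem of at most $t^3$ links.
* Likewise, it lies in the second stem of at most $t^3$ links.
* By property 3, if $x$ lies in one bridge, then every other bridge containing $x$ shares its index $a$ or its index $b$. So $x$ lies in at most $2t^3$ bridges.

Suppose that $D$ has treewidth less than $w$. For each link, add one unit of weight to one of its vertices. By (T2), there is a set $T$ of at most $w$ vertices such that every component of $D-T$ has weight at most $t^4/2$. The set $T$ meets at most $4wt^3=t^4/4$ links.

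Form a bipartite graph whose sides are the $t^2$ indices $(a,u)$ and the $t^2$ indices $(b,v)$, with an edge for each link avoiding $T$. It has at least $3t^4/4$ edges. Links corresponding to adjacent edges share a root. Hence the links of each component of the bipartite graph lie in a single component of $D-T$, and each component of the bipartite graph has at most $t^4/2$ edges.

A component with sides of sizes $y$ and $z$ therefore has at most
$$\min\{yz,\ t^4/2\}\le\sqrt{yz\cdot t^4/2}\le\frac{t^2}{\sqrt2}\cdot\frac{y+z}{2}$$
edges. Summing over components gives at most $t^4/\sqrt2<3t^4/4$ edges, a contradiction. So $D$ has treewidth at least $w$, as required. ∎

**Proof of Theorem 3.** By (T1), choose $w\ge2$ such that treewidth at least $w$ forces an $H$ minor. If $H$ is connected, apply Theorem 10 to the connected subgraphs of $G$ that have an $H$ minor.

In general, let $H$ have $b$ components. Apply Theorem 10 to the connected subgraphs of treewidth at least $w$. We obtain either the required packing, or a set $X$ of at most $f_w(k)$ vertices such that $G'=G-B(X,4d)$ has treewidth less than $w$.

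In the second case, consider the minimal subgraphs $D$ of $G-B(X,5d)$ that have an $H$ minor. Each graph $G[B(V(D),d)]$ is a subgraph of $G'$ with at most $b$ components. If $k$ of these graphs are disjoint, the corresponding subgraphs $D$ form a $d$-packing. Otherwise, (T3) gives a set of at most $2b^2w(k-1)$ vertices that is within distance $d$ of every such $D$. Add this set to $X$. ∎

## 6. Sharpness

**Proof of Theorem 2(a).** For the upper bound, apply Theorem 1 with $\lfloor R/4\rfloor\ge d$ in place of $d$.

For the lower bound we subdivide the standard examples for disjoint cycles. Suppose that every edge of a graph is replaced by a path of the same length, at least $2R+1$. Then every cycle meeting $B(x,R)$ contains an original vertex nearest to $x$, fixed in advance. So, for meeting cycles, each ball of radius $R$ can be replaced by one original vertex.

Erdős and Pósa [14] give graphs with no $k$ disjoint cycles in which $\Omega(k\log k)$ vertices are needed to meet all cycles. Replacing each edge by a path of length $\max\{2R+1,\ell\}$ shows that $F=\Omega(k\log k)$.

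Next put $q=\lceil\ell/(2R+1)\rceil$. If $q\le2$, then $k\ell/R=O(k)$ and we are done. Otherwise take $k-1$ disjoint copies of $K_{2q-1}$, and replace each edge by a path of length $2R+1$.

A cycle is long exactly when it uses at least $q$ original vertices. So no copy contains two disjoint long cycles. On the other hand, at least $q$ original vertices are needed to meet all long cycles in one copy. Hence $F\ge(k-1)q=\Omega(k\ell/R)$. ∎

**Proof of Theorem 2(b).** Fix $N\ge1$. By Erdős [15], there is a tournament on some set $\{1,\dots,q\}$ such that, for every set $I$ of at most $4N$ vertices, some vertex outside $I$ beats all of $I$. Let $O(i)$ consist of $i$ and the vertices that $i$ beats.

Start with disjoint long *base cycles* $C_1,\dots,C_q$. Take them long enough that all attachment points chosen below can be kept more than $4d$ apart along them. All added paths have new inner vertices.

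1. For each $i<j$, join $C_i$ to $C_j$ by a path of length $d$, with midpoint $z_{ij}$. Call the resulting graph $G_1$. The attachment points divide the base cycles into *arcs*.
2. For each $i<j$, each $u\in O(i)$ and each arc of $C_u$, add a path of length $d$ from $z_{ij}$ to an inner vertex of that arc. The vertex of this path at distance $d/4$ from $z_{ij}$ is *special*.
3. Join every two special vertices by a path of length $d$.

Every cycle is of one of three types: it contains a special vertex, it is a base cycle, or it is another cycle of $G_1$. Two cycles of the first type are within distance $d$, and so are two base cycles.

A cycle of the third type contains some $z_{ij}$ and a whole arc of $C_i$. For two such cycles, with first indices $i$ and $i'$, we have $i'\in O(i)$ or $i\in O(i')$. By step 2, they are also within distance $d$. Hence there is no $d$-packing of four cycles.

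Call the union of the paths through $z_{ij}$ from steps 1 and 2 a *spider*. It meets only the base cycles with indices in $O(i)\cup\{j\}$.

Every special vertex is at distance at least $3d/4$ from all base cycles. So a path of length less than $7d/4$ that ends on a base cycle cannot contain a whole path from step 3. Nor can it run along a base cycle from one attachment point to another. Consequently, for each ball of radius $R<7d/4$, there are two spiders that together meet every base cycle met by the ball.

Given $N$ balls, let $I$ be the set of the at most $4N$ indices of their spiders. Choose $u\notin I$ that beats all of $I$. Then none of the balls meets $C_u$. Since $N$ was arbitrary, $F=\infty$. ∎

The best constant factor in the radius for long cycles thus lies between $7/4$ and $4$; we do not determine it. We also leave open whether $f_H(k)=O_H(k\log k)$ is possible in Theorem 3.
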